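\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Instability for every non--Brjuno frequency ratio]
{Lyapunov instability of analytic elliptic equilibria for every non--Brjuno frequency ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Elliptic equilibria, Lyapunov stability, small divisors, Brjuno condition}

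\begin{abstract}
We consider elliptic equilibria of real analytic Hamiltonian systems with two degrees of freedom and frequencies of opposite signs. For every frequency ratio which violates the Brjuno condition, however slowly the Brjuno series diverges, we construct a Hamiltonian whose equilibrium is Lyapunov unstable.

This is the counterpart, for the stability problem, of Yoccoz's theorem on Siegel's center problem. The arithmetical hypothesis cannot be weakened.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Lyapunov stability of the origin of $\R^4$ for germs of real analytic Hamiltonians
\begin{equation}\label{H}
H=\omega_1I_1+\omega_2I_2+O(3),\qquad I_j=\tfrac12(x_j^2+y_j^2),\quad \omega_1\omega_2\ne0 .
\end{equation}
As in Siegel's center problem, one would like to know for which frequencies the linear part decides the matter, that is, when \emph{all} Hamiltonians (\ref{H}) are stable. If $\omega_1\omega_2>0$ they are, by conservation of energy. If $\omega_1/\omega_2$ is a negative rational number there are classical unstable examples (see \cite{Fayad}). The remaining case is a small divisor problem.

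For holomorphic germs $e^{2\pi i\alpha}z+O(z^2)$, where stability is equivalent to linearizability, the answer is known. All of them are stable if
\[
B(\alpha)=\sum_{n\ge0}\frac{\log q_{n+1}}{q_n}<+\infty ,
\]
where $p_n/q_n$ are the convergents of $\alpha$ \cite{Brjuno}. Yoccoz \cite{Yoccoz} constructed an unstable germ for every other $\alpha$. Carletti and Marmi \cite{CM} showed that something survives when the series diverges slowly: the formal linearization lies in an ultradifferentiable class determined by the rate of divergence. Carletti \cite{Carletti} deduced stability over long times. For a Hamiltonian system, stability concerns real orbits only and is much weaker than linearizability. One may therefore wonder whether conditions like those of \cite{CM} suffice for perpetual stability. We prove that they do not.

Let us recall what is known when $\omega_1/\omega_2$ is negative and irrational. By Arnold's theorem \cite{Arnold,MeyerSchmidt} the origin is stable unless the Birkhoff normal form vanishes identically on the line $\omega_1I_1+\omega_2I_2=0$. An unstable example must thus satisfy infinitely many exact equations. For analytic area preserving maps, R\"ussmann \cite{Russmann} proved stability under the Brjuno condition. Berger \cite{Berger} obtained unstable elliptic fixed points of such maps, with Liouville rotation numbers chosen in the course of an Anosov--Katok construction. Fayad \cite{Fayad} constructed unstable analytic equilibria with four or more degrees of freedom, and with three under a doubly exponential Liouville condition, and left the case of two open; see \cite{FPSS} for recent progress in higher dimension. Trujillo \cite{Trujillo} gave Gevrey examples with two degrees of freedom.

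Our main result (Theorem \ref{main}) is that \emph{for every negative non--Brjuno ratio $\omega_1/\omega_2$ there is an unstable Hamiltonian} (\ref{H}). It applies for instance when $\log q_{n+1}\sim q_n/n$. In that case the linearized conjugacy equation is solvable with arbitrarily small loss of analyticity, and the instability comes from the joint effect of many small divisors. To show that the result cannot be improved, we check in Appendix \ref{appC} that Brjuno ratios admit no such example.

The proof goes as follows. We write the system on the energy level $h$ as a time periodic Hamiltonian depending on the parameter $h$. One small divisor allows us to cut a layer of depth comparable to $q_n^{-1}\log q_{n+1}$ from its complex domain, in the sense that every sufficiently small perturbation defined on the cut domain is conjugate, on the real phase space, to a small perturbation defined on the whole domain. If $B(\alpha)=+\infty$, finitely many cuts make the domain so thin that a single resonant harmonic produces a drift of macroscopic length. We insert this harmonic with a factor $h$ and start again.

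Passing from deep scales to shallow ones by gluing is Yoccoz's idea \cite{Yoccoz}. Deformations of complex structures were used for symplectic maps by Berger \cite{Berger}. Our cuts are modelled on Grauert's method of bumps, and in place of the uniformization theorem we use a symplectic version of Forstneri\v c's splitting lemma \cite{Forstneric}. The use of a conserved quantity to switch on a resonant drift comes from \cite{Fayad}.

\section{The stability problem}

Rational numbers are counted as non--Brjuno.

\begin{theorem}\label{main}
Let $\omega_1\omega_2<0$ and suppose that $\omega_1/\omega_2$ is not a Brjuno number. There is a real analytic Hamiltonian (\ref{H}) for which the origin is Lyapunov unstable.
\end{theorem}

Together with Proposition \ref{stable} this gives the following.

\begin{corollary}
The origin is stable for all real analytic Hamiltonians (\ref{H}) with given frequencies if and only if $\omega_1\omega_2>0$ or $\omega_1/\omega_2$ is a Brjuno number.
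\end{corollary}

The flow preserves volume, so stability in the past and in the future are equivalent. Exchanging the indices and multiplying $H$ by a constant, we may assume that $(\omega_1,\omega_2)=(\alpha,-1)$ with $0<\alpha\le1$. If $\alpha=p/q$, the classical example
\[
\alpha I_1-I_2+\re\big((x_1+iy_1)^{2q}(x_2+iy_2)^{2p}\big)
\]
has orbits asymptotic to the origin, on the invariant set where $I_2=\alpha I_1$ and the last term vanishes. From now on $\alpha\in(0,1)$ is irrational. If $p/q$ is a convergent of $\alpha$, we write $q_+$ for the next denominator and put $\eps=q\alpha-p$, so that $1/(2q_+)<|\eps|<1/q_+$.

\subsection{Time periodic Hamiltonians on complex domains}

Let $\X=(\C/2\pi\Z)^2\times\C^*$, with points $x=(\theta,\tau,I)$. Distances and Lipschitz constants refer to the flat metric $|d\theta|^2+|d\tau|^2+|dI/I|^2$, except that distances between subsets of the $I$--plane are Euclidean. We put
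\[
s=\im(\theta-\alpha\tau),\qquad t=\im\tau,\qquad \|f\|=\sup|f|/|I|^2 .
\]
Functions and maps may depend holomorphically on a parameter $h$ with $|h|<1$, and suprema include $h$. They are \emph{real} if they commute with complex conjugation of all the variables.

To a function $f$ we attach the form and the vector field
\[
\lambda_f=I\,d\theta-(\alpha I+f)\,d\tau,\qquad
X_f=\partial_\tau+(\alpha+f_I)\partial_\theta-f_\theta\partial_I .
\]
The field $X_f$ spans the kernel of $d\lambda_f$. A \emph{canonical map} is a holomorphic map $\Gamma=(\theta+\mathsf a,\tau,I+\mathsf b)$, given together with a function $W$ such that $\Gamma^*(I\,d\theta)-I\,d\theta-dW$ is a multiple of $d\tau$. Its \emph{size} is $\|I\mathsf a\|+\|\mathsf b\|+\|W\|$. The composition $\Gamma_1\circ\Gamma_2$ is given the function $W_1\circ\Gamma_2+W_2$. We define $\Gamma^\sharp G$ by
\[
\Gamma^*\lambda_G=\lambda_{\Gamma^\sharp G}+dW .
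\]
Then $\Gamma$ sends $X_{\Gamma^\sharp G}$ to $X_G$, and
\begin{equation}\label{affine}
(\Gamma_1\circ\Gamma_2)^\sharp=\Gamma_2^\sharp\Gamma_1^\sharp,\qquad
\Gamma^\sharp(G+R)=\Gamma^\sharp G+R\circ\Gamma .
\end{equation}
If $S$ is a function, possibly depending on $r\in[0,1]$, the flow $\Gamma_r$ of $S_I\partial_\theta-S_\theta\partial_I$ is canonical, with $\partial_rW_r=(IS_I-S)\circ\Gamma_r$. For any family $G_r$, Cartan's formula gives
\begin{equation}\label{cartan}
\partial_r(\Gamma_r^\sharp G_r)=(\partial_rG_r-X_{G_r}S)\circ\Gamma_r .
\end{equation}
When $S$ does not depend on $r$ we write $\exp S=\Gamma_1$.

Let $\Delta=\{|I|<10\}$ and $w_*(I)=-2\log|I|$. For a function $w$ on $\Delta\setminus\{0\}$ put
\[
\Omega(w,L)=\{x\in\X:\ I\in\Delta,\ -w(\bar I)<s<w(I),\ |t|<L-\log|I|\}.
\]

\begin{definition}
A \emph{profile} is a Lipschitz superharmonic function $w$ on $\Delta\setminus\{0\}$ such that $w\le w_*+4$ everywhere and $w>0$ on $(0,2]$. For any continuous $w$, we denote by $\cB(w,q)$ the set of real holomorphic functions $f$ on $\Omega(w,q^2)\times\{|h|<1\}$ with $\|f\|\le e^{-\sqrt q}$.
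\end{definition}

The set $\cB(w,q)$ is compact for locally uniform convergence, and it decreases when $w$ or $q$ increases. If $w$ is a profile, $\Omega(w,L)$ is pseudoconvex and invariant under conjugation. For $L\ge1$ it contains the real phase space
\[
\cR=\{\theta,\tau\text{ real},\ 0<I\le2\}.
\]
Moreover $w(I)+w(\bar I)<-1/4$ for $|I|\ge8$, so the circle $\partial\Delta$ will play no role.

\subsection{Using one small divisor to cut the domain}

Let $w$ be a profile. Let $V$ be the intersection of $\Delta$ with an open half plane whose closure avoids $0$, and let $v$ be a Lipschitz harmonic function on $V$. We say that $v$ is a \emph{cut of depth $b$} if
\begin{itemize}
\item[(i)] $v\ge w-b$ on $V$;
\item[(ii)] $v\ge w+5b$ on $\partial V\cap\Delta$;
\item[(iii)] the set
\[
Z=\{(I,s):\ I\in V,\ s\ge v(I)-4b,\ -w(\bar I)-b\le s\le w(I)+b\}
\]
is disjoint from its mirror image under $(I,s)\mapsto(\bar I,-s)$.
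\end{itemize}
Put $\hat w=\min(w,v)$ on $V$ and $\hat w=w$ elsewhere. By (ii), $\hat w$ is Lipschitz and superharmonic. By (iii), $v>4b$ on $V\cap(0,2]$. Hence $\hat w$ is a profile.

\begin{lemma}\label{cut}
Let $C_0\ge1$ and let $p/q$ be a convergent with $q$ large enough in terms of $C_0$. Assume that
\[
q^{-1/8}\le b\le 1/100,\qquad q_+\ge e^{3qb},
\]
that $v$ is a cut of depth $b$, that $w$ and $v$ are locally $C_0$--Lipschitz, and that $|I|\ge1/C_0$ on $V$. Then for every $G\in\cB(\hat w+q^{-1/4},q_+)$ there are $f\in\cB(w,q)$ and a real canonical map $\Gamma$, of size at most $e^{-\sqrt q}$ on the $q^{-2}$--neighbourhood of $\cR$, such that $f=\Gamma^\sharp G$ near $\cR$.
\end{lemma}

\begin{proof}
Constants $C$ depend only on $C_0$. Put $\sigma=q^{-1/2}$ and $\mu=q^{-1/4}$, so that $q^{-1}\log q\ll\sigma\ll\mu\ll b$. Let
\[
\Omega=\Omega(w+1/q,\,q^2+1),\qquad \Omega^+=\Omega(\hat w+\mu/2,\,q_+^2/2).
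\]
The function $G$ is defined on the $\mu/C$--neighbourhood of $\Omega^+$. We shall cover $\Omega$ by two open sets, put a Hamiltonian on each, and glue them by Lemma \ref{glue} with $\delta=q^{-3}$.

\smallskip
\emph{Step 1: a shear.} Let $g$ be holomorphic on $V$ with $\re g=v$. For $I\in V$ put
\[
\ell=s-v(I),\qquad u=\exp\big(-i(q\theta-p\tau)-qg(I)\big),\qquad E=I+u .
\]
Then $|u|=e^{q\ell+\eps t}$ and $X_0u=-i\eps u$. Since $V$ is convex, the map
\[
\Phi=\exp\frac u{iq}:\ (\theta,\tau,I)\longmapsto\big(\theta+i(g(E)-g(I)),\,\tau,\,E\big)
\]
is defined and injective where $I,E\in V$. It preserves $u$ and $\ell$. By (\ref{affine}) and (\ref{cartan}),
\begin{equation}\label{shear}
\Phi^\sharp G=\eps u/q+G\circ\Phi .
\end{equation}
Let $Y=\{x\in\Omega: I\in V,\ \ell>-3b\}$. On $Y$ we have $|\eps t|\le1$, $\ell\le b+1/q$ by (i), and $\dist(I,\partial V)\ge b/C$ by (ii). By (iii), $Y$ is disjoint from its conjugate $\bar Y$. Although $u$ may be large on $Y$, the small divisor compensates for it:
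\begin{equation}\label{small}
|\eps u|\le e^{qb+2}/q_+\le e^{2-2qb}.
\end{equation}

\smallskip
\emph{Step 2: the covering.} The function
\[
D(I)=\max\big(v(I)-w(I),\,-v(I)-w(\bar I)\big)
\]
is subharmonic and Lipschitz on $V$. The set $A_0=\{D\le\sigma\}$ lies in $\{|I|<8\}$, at distance at least $b/C$ from $\partial V$. Take the closed squares of a grid of mesh $\sigma$ which meet $A_0$, and let $A$ be their union with the holes filled in. Then $A\subset V$ is a union of squares, $\C\setminus A$ is connected, and $A_0$ lies in the interior of $A$. By the maximum principle,
\begin{equation}\label{D}
D(E)\le C\sigma\quad\text{whenever }\dist(E,A)\le\sigma .
\end{equation}
From the formula for $|u|$ we also get
\begin{equation}\label{face}
x\in Y,\quad 1/q\le|u|\le20\quad\Longrightarrow\quad|\ell|\le\sigma/2\ \text{ and }\ I\in A_0 .
\end{equation}

Write $[y]=\max(0,\min(y,1))$. On $Y$ define
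\[
\varphi_1=[-1-\ell/b],\qquad
\varphi_2=\begin{cases}[2\dist(E,A)/\sigma-1]&\text{if }|u|\ge1/q,\\ 0&\text{otherwise,}\end{cases}
\]
with $\dist(E,\emptyset)=+\infty$. By (\ref{face}), $\varphi_2=0$ where $|u|\le\sigma/2$. Also $\varphi_2=1$ where $|u|\ge20$. The supports of $\varphi_1$ and $\varphi_2$ are disjoint. Let $\varphi=\varphi_1+\varphi_2$ on $Y$, extend it to $\bar Y$ by conjugation, and put $\varphi=1$ on the rest of $\Omega$. Then $\varphi:\Omega\to[0,1]$ is locally $Cq^{3/2}$--Lipschitz.

The set $\{\varphi<1\}$ lies in $Y\cup\bar Y$. The set $\{\varphi>0\}$ is the disjoint union of three open sets $P$, $\bar P$ and $F$. Here $P=\{x\in Y:\varphi_2>0\}$, and $F$ is obtained by removing from $\Omega$ the set $Y\cap\{\ell\ge-b\}$ and its conjugate.

\smallskip
\emph{Step 3: the two Hamiltonians.} Clearly $F\subset\Omega(\hat w+1/q,q^2+1)\subset\Omega^+$. We claim that $\Phi$ maps $Y\cap\{\varphi<1\}$ into $\Omega^+$. Let $x$ belong to this set.

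If $|u|\le1/q$, then $\ell<0$. As $x\notin\bar Y$, it follows that $x\in\Omega(\hat w+1/q,q^2+1)$, and $\Phi$ moves $x$ by at most $C/q$.

If $|u|>1/q$, then $\dist(E,A)<\sigma$ and $|u|\le20$. At $\Phi(x)$ the function $s$ takes the value $s'=v(E)+\ell$. By (\ref{D}) and (\ref{face}),
\[
-w(\bar E)-C\sigma\le s'\le\hat w(E)+C\sigma .
\]
In particular $(E,s')\in Z$, so $(\bar E,-s')\notin Z$. Thus $-s'<v(\bar E)$ if $\bar E\in V$. In all cases $-s'\le\hat w(\bar E)+C\sigma$, which proves the claim.

We can therefore define
\[
G_0=\Phi^\sharp G\ \text{ on }Y\cap\{\varphi<1\},\qquad
G_1=G\ \text{ on }F,\qquad G_1=\eps u/q\ \text{ on }P,
\]
and extend by conjugation to real functions on $\{\varphi<1\}$ and $\{\varphi>0\}$ respectively. By (\ref{shear}) and (\ref{small}), $\|G_0\|,\|G_1\|\le e^{-qb}$.

\smallskip
\emph{Step 4: the transition map.} The overlap $\{0<\varphi<1\}$ consists of the two open sets
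\[
Y\cap\{-2b<\ell<-b\},\qquad K=\{x\in Y:\ 0<\varphi_2<1\}
\]
and their conjugates. On the first, $\Phi$ has size at most $Ce^{-qb}$ and $\Phi^\sharp G_1=G_0$. On $K$ we have $G_1=\Phi^\sharp0$ and $G_0=\Phi^\sharp G$, so we must conjugate $G$ to $0$ on $\Phi(K)$. This is possible because the linear flow has a cross section there.

On $K$ we have $I\in A_0$ and $\sigma/2<\dist(E,A)<\sigma$. Choose a base point in each component of $A$, let $\xi_0$ be the one in the component of $I$, and put
\[
T(x)=\frac i\eps\int_{\xi_0}^I\frac{d\xi}{E-\xi},
\]
the integral being taken along a path in $A$. Since $\C\setminus A$ is connected, no loop in $A$ winds around $E$. So $T$ is a single valued holomorphic function on $K$. The path can be chosen of length at most $C/\sigma$, whence $|T|\le Cqq_+$. By construction $ue^{-i\eps T}=E-\xi_0$. In other words, the $X_0$--orbit of $y=\Phi(x)$ meets the hypersurface
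\[
\Sigma=\{u-I+\xi_0=0\}
\]
at the complex time $T(x)$. At that point the time derivative of $u-I+\xi_0$ has modulus $|\eps(E-\xi_0)|\ge\sigma/(4q_+)$.

The flow of $X_0$ preserves $I$ and $s$, and $|T|\ll q_+^2$. Hence this orbit stays in $\Omega^+$ for all complex times of modulus at most $|T|+1$. Call a quantity \emph{negligible} if it is $O(q_+^Ce^{-\sqrt{q_+}})$. The flow of $X_0$ is a translation, so direct integration shows that for these times and $0\le r\le1$ the orbit $\phi_r^{t'}(y)$ of $X_{rG}$ differs negligibly from that of $X_0$. By Rouch\'e's theorem it meets $\Sigma$ at a unique time $T_r(y)$ with $|T_r(y)-T(x)|<1$, and $T_r$ is holomorphic. The function
\[
S_r(y)=-\int_0^{T_r(y)}G(\phi_r^{t'}(y))\,dt'
\]
is holomorphic and negligible on $\Phi(K)$, and $X_{rG}S_r=G$. Let $\Psi$ be the canonical map generated by the family $S_r$ at $r=1$. Formula (\ref{cartan}), applied to the family $rG$, gives $\Psi^\sharp G=0$.

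The first derivatives of $\Phi$ on $K$, of $\Phi^{-1}$ on $\Phi(K)$, and of their functions $W$, are at most $Cq$. By Cauchy's estimates, $\Phi^{-1}\circ\Psi^{-1}\circ\Phi$ is thus defined and of negligible size at the points of $K$ at distance at least $\delta/12$ from $\partial K$. By (\ref{affine}) it transforms $G_1$ into $G_0$.

\smallskip
\emph{Step 5: gluing.} Extend the transition map by conjugation. Its size is at most $Ce^{-qb}$, and $qb\ge q^{7/8}$, so Lemma \ref{glue} applies. It gives a real function $f$ with $\|f\|\le q^Ce^{-qb}\le e^{-\sqrt q}$, defined at all points of $\Omega$ at distance more than $\delta$ from $\partial\Omega$. These points include $\Omega(w,q^2)$ and the $q^{-2}$--neighbourhood of $\cR$. This neighbourhood does not meet $Y\cup\bar Y$, because $v>4b$ on $V\cap(0,2]$ and $\dist(I,\partial V)\ge b/C$ on $Y$. So it lies in $F\cap\{\varphi=1\}$, and we take for $\Gamma$ the map $\Gamma_1$ of Lemma \ref{glue}.
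\end{proof}

\subsection{Drift along a resonance in a thin domain}

\begin{lemma}\label{drift}
Let $0<\rho<1/100$, let $C_0\ge1$, and let $p/q$ be a convergent with $q$ large enough in terms of $\rho$ and $C_0$. Assume that
\begin{equation}\label{depth}
q^{-1/8}\le b\le1/100,\qquad q_+\ge e^{1000qb/\rho},
\end{equation}
and that $w$ is a locally $C_0$--Lipschitz profile with $w\le17b$ on $\{\re I>\rho\}$. Then there is a real holomorphic function $S$ on $\Omega(w,q^2)$, independent of $h$, such that for every $G\in\cB(w+q^{-1/4},q_+)$:
\begin{enumerate}
\item the function $f=G+hX_GS$ belongs to $\cB(w,q)$;
\item if $h=q_+^{-1/2}$ and $R$ is a smooth real function on $\cR\cap\{3\rho\le I\le1/2\}$ with $|R_\theta|,|R_I|\le qh^2$, then $X_{f+R}$ has a real orbit along which $I$ increases from $3\rho$ to $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\Omega(w+1/q,q^2+1)$, $\Lambda=40qb/\rho$, $\psi=q\theta-p\tau$ and
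\[
u=\exp\big(-i\psi+\Lambda(I-2\rho)\big).
\]
On $\Omega\cap\{\re I>\rho\}$ we have $|u|\le\exp(18qb+\Lambda(\re I-2\rho))$. Apply Lemma \ref{cousin} with $\varphi=[\re I/\rho-1]$, $\delta=q^{-3}$, $r=0$ and $r'=1$. It gives $u=S^1-S^0$ on $\Omega\cap\{\rho<\re I<2\rho\}$, with $\|S^i\|\le e^{19qb}$ on $D^i_1$. The functions $u-S^1$ and $-S^0$ patch together to a holomorphic function $U$. On the $\delta$--neighbourhood of $\Omega(w,q^2)$ it satisfies
\[
\|U\|\le e^{10\Lambda},\qquad \|U-u\|\le e^{19qb}\ \text{ on }\{\re I>2\rho\}.
\]
Replace $U$ by its Fourier component proportional to $e^{-i\psi}$. The domain is invariant under real translations of the angles, so both bounds persist, and now $X_0U=-i\eps U$. With $U^*(x)=\overline{U(\bar x)}$, put
\[
S=\frac{ie^{-11\Lambda}}{2\eps}(U-U^*),\qquad\text{so that}\qquad X_0S=\frac{e^{-11\Lambda}}2(U+U^*).
\]
Thus $\|X_0S\|\le e^{-\Lambda}$. The norms of $G$ and of $X_GS-X_0S=G_IS_\theta-G_\theta S_I$ are $O(q_+^Ce^{-\sqrt{q_+}})$ on the $\delta/2$--neighbourhood of $\Omega(w,q^2)$. This proves (1).

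Put $m(I)=e^{\Lambda(I-2\rho-11)}$. For $I\ge3\rho$ we have $m\ge e^{40qb-11\Lambda}$, while $h\le e^{-12\Lambda}$ by (\ref{depth}). By Cauchy's estimates, on the real region under consideration,
\[
f+R=h\,m(I)\cos\psi+R',\qquad |R'_\theta|,|R'_I|\le e^{-qb}hm .
\]
Since $|\eps|\le h^2$, the equations of motion give
\[
\dot\psi=qhm\,(\Lambda\cos\psi+o(1)),\qquad \dot I=qhm\,(\sin\psi+o(1)),
\]
uniformly as $q\to\infty$. An orbit starting at $\psi=\pi/2$, $I=3\rho$ cannot leave the strip $|\psi-\pi/2|\le\pi/4$ through its sides, and in this strip $\dot I\ge qhm/2$. This proves (2).
\end{proof}

\subsection{A divergent Brjuno series makes the domain thin}

This is the only place where the arithmetical hypothesis is used. The point is that the total depth of the cuts needed to reach the situation of Lemma \ref{drift} is bounded, however small the available depths are.

\begin{proposition}\label{stage}
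Assume that $B(\alpha)=+\infty$. Let $0<\rho<1/100$, $2\le c\le3$ and $Q\ge1$. There are denominators $Q\le Q_0<\dots<Q_n$ of convergents of $\alpha$ and profiles $w_0=w_*+c,\ w_1,\dots,w_n$ with the following properties.
\begin{enumerate}
\item For $j<n$, Lemma \ref{cut} applies to $Q_j$ and to a cut of $w_j$, and $w_{j+1}=\hat w_j+Q_j^{-1/4}$.
\item Lemma \ref{drift} applies to $\rho$, $Q_n$ and $w_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $y=\im I$. Put $M=6(w_*(\rho/2)+8)$, $\kappa=M/\rho$ and
\[
k(I)=M\big(\re I/\rho-1-\log|I/\rho|\big).
\]
This harmonic function has a saddle at $\rho$. It satisfies $k(\rho/2)\ge M/6$, and $k\le0$ on the line $\re I=\rho$. From $\log(1+z^2)\le|z|$ for real $z$ we get
\begin{equation}\label{saddle}
k(I)\ge k(\re I)-\kappa|y|\ge-\kappa|y|\qquad\text{for }\re I\ge\rho/2 .
\end{equation}
We use five harmonic functions, on the following subsets of $\Delta$:
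\begin{align*}
v_{1,2}&=w_*+4\mp2\kappa y &&\text{on } V_{1,2}=\{\pm2\kappa y>1\},\\
v_{3,4}&=k\mp\kappa y &&\text{on } V_3=V_4=\{\re I>\rho/2\},\\
v_5&=0 &&\text{on } V_5=\{\re I>\rho\}.
\end{align*}
Along with the current profile $w$ we keep numbers $a_i\ge0$ such that $w\le v_i+a_i$ on $V_i$. Such numbers exist for $w_*+c$. All our cuts will be of the form $v_i+\mathrm{const}$, so $C_0$ can be fixed in terms of $\rho$.

We go through the convergents with $\log q_+\ge q^{9/10}$ in increasing order, starting far enough, and assign to each the depth
\[
b=\min\Big(\frac1{100},\ \frac{\rho\log q_+}{1000\,q}\Big).
\]
Then (\ref{depth}) holds. By Appendix \ref{appA} we have $\sum b=+\infty$ and $\sum q^{-1/4}\le1$. The second inequality keeps all profiles below $w_*+4$. At each convergent we follow the first rule below that applies. In the first three cases we cut with $v=v_i+a_i-b$ on $V_i$, so that (i) is automatic.

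\smallskip
\emph{Rule 1: if $\max(a_1,a_2)>3$, take an $i$ which realizes this maximum.} On $\partial V_i\cap\Delta$ we have $v\ge w_*+6-b$, which gives (ii). Condition (iii) holds because $V_i$ is disjoint from its conjugate.

\smallskip
\emph{Rule 2: if $a=\max(a_3,a_4)>11b$, take an $i$ which realizes this maximum.} Since $a_1,a_2\le3$, we have $w\le w_*+7-2\kappa|y|$ everywhere. On the line $\re I=\rho/2$, (\ref{saddle}) gives $v\ge M/6-2\kappa|y|\ge w+1$, so (ii) holds. Suppose that $(I,s)$ and $(\bar I,-s)$ both lie in $Z$. Adding $s\ge v(I)-4b$ and $-s\ge v(\bar I)-4b$ we get $k(I)+a\le5b$. On the other hand
\[
|s|\le\max(w(I),w(\bar I))+b\le k(I)+a-\kappa|y|+b ,
\]
so $\kappa|y|\le6b$. Now (\ref{saddle}) gives $a\le5b+\kappa|y|\le11b$, a contradiction. Thus (iii) holds.

\smallskip
\emph{Rule 3: if $a_5>17b$, take $i=5$.} Since $a_3,a_4\le11b$, we have $w\le11b$ on the line $\re I=\rho$, while $v>16b$. This gives (ii). Condition (iii) holds because $s>0$ on $Z$.

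\smallskip
\emph{Rule 4: otherwise stop.} Then $w\le17b$ on $V_5$, and Lemma \ref{drift} applies.

\smallskip
After a cut we replace $w$ by $\hat w+q^{-1/4}$. Accordingly we subtract $b$ from the chosen $a_i$ and add $q^{-1/4}$ to all five numbers. They remain nonnegative, and their sum drops by $b-5q^{-1/4}\ge b/2$. Since $\sum b=+\infty$, the process stops.
\end{proof}

\subsection{Construction of the unstable Hamiltonian}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: an infinite sequence of systems.} Apply Proposition \ref{stage} successively with $\rho=10^{-3},10^{-4},\dots$, and call each application a \emph{stage}. A stage starts from $w_*+c$, where $c-2$ is the sum of $q^{-1/4}$ over all denominators used before. We have $c\le3$ if the very first denominator is large. Each stage starts at a denominator which is large in terms of its $\rho$ and of the earlier stages, as specified in Step 3.

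Number all the steps consecutively, with data $(w_j,Q_j)$, $j\ge0$. For each $j$, Lemma \ref{cut} or Lemma \ref{drift} produces an element of $\cB(w_j,Q_j)$ from any element of $\cB(w_{j+1},Q_{j+1})$. Start from the zero function at index $n$, descend to index $0$, and let $n\to\infty$. By Montel's theorem and a diagonal extraction we obtain $f_j\in\cB(w_j,Q_j)$, for all $j$, such that
\begin{equation}\label{tower}
f_j=\Gamma_j^\sharp f_{j+1}\ \text{ near }\cR\qquad\text{or}\qquad f_j=f_{j+1}+hX_{f_{j+1}}S_j ,
\end{equation}
according as step $j$ is a cut or the last step of a stage. Here $\Gamma_j$ is as in Lemma \ref{cut} and $S_j$ is as in Lemma \ref{drift}.

\smallskip
\emph{Step 2: an equilibrium in $\R^4$.} The domain of $f_0$ contains the set where $0<|I|\le1$ and $|\im\theta|,|\im\tau|\le1-\log|I|$. Estimating Fourier coefficients and removing the singularity at $I=0$, we get
\[
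f_0=\sum_{j,k\in\Z}I^{|j|+|k|+2}c_{jk}(I,h)\,e^{i(j\theta+k\tau)},
\]
where $c_{jk}$ is holomorphic and bounded by $e^{-|j|-|k|}$ on the unit bidisc. For $z_1=x_1+iy_1$ and $z_2=x_2+iy_2$ put
\[
I=|z_1|^2,\quad I'=|z_2|^2,\quad\theta=2\arg z_1,\quad\tau=2\arg z_2,\quad H=\alpha I-I',\quad\nu=\frac{I'}{\alpha I},
\]
and define
\[
\tilde f=\sum_{j,k}I^{|j|+|k|+2}c_{jk}(I,H)\ \nu^{|k|+1}\big(1+(|k|+1)(1-\nu)\big)\ e^{i(j\theta+k\tau)} .
\]
Since $1-\nu=H/(\alpha I)$, this can be rewritten as
\[
\tilde f=\frac{I'}\alpha\sum_{j,k}c_{jk}(I,H)\,\big(I^{|j|}e^{ij\theta}\big)\big((I'/\alpha)^{|k|}e^{ik\tau}\big)\Big(I+\frac{|k|+1}\alpha H\Big).
\]
The two middle factors are monomials in $z_1,\bar z_1,z_2,\bar z_2$. So $\tilde f/I'$ is real analytic near the origin and vanishes there. The forms $I\,d\theta$ and $I'd\tau$ are polynomial. Hence
\[
\lambda=I\,d\theta-(I'+\tilde f)\,d\tau
\]
is real analytic near the origin, where $d\lambda$ takes the value $4(dx_1\wedge dy_1-dx_2\wedge dy_2)$. Consider the Hamiltonian $H$ with the symplectic form $d\lambda$. By the analytic Darboux theorem it takes the form (\ref{H}), with frequencies proportional to $(\alpha,-1)$. It remains to show that it is unstable.

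On the level $H=h$, in the coordinates $(\theta,\tau,I)$, we have $d\lambda=d\lambda_{\tilde f}$. So the orbits on this level are those of $X_{\tilde f}$, up to parametrization. The function $\nu^{n}(1+n(1-\nu))$ equals $1$ at $\nu=1$ and has derivative $n(n+1)\nu^{n-1}(1-\nu)$. In view of the exponential decay of the $c_{jk}$, for each $\rho>0$ we get
\begin{equation}\label{jet}
\tilde f=f_0+O(h^2)\quad\text{in the $C^1$ norm on }\cR\cap\{\rho\le I\le3/4\},
\end{equation}
with a constant depending only on $\alpha$ and $\rho$.

\smallskip
\emph{Step 3: escaping orbits.} Consider the stage with parameter $\rho$, let $J$ be its last step, and take $h=(Q_J)_+^{-1/2}$. If $j<J$ is the last step of an earlier stage, put $\Gamma_j=\exp(-hS_j)$. By (\ref{cartan}) and (\ref{tower}),
\[
f_j=\Gamma_j^\sharp f_{j+1}+O(h^2)\quad\text{in the $C^1$ norm on }\cR\cap\{\rho/2\le I\le1\}.
\]
The constant depends only on $\rho$ and the earlier stages, because $f_{j+1}$ lies in $\cB(w_j+Q_j^{-1/4},(Q_j)_+)$ whatever the later choices are. These finitely many maps $\Gamma_j$ are $O(h)$--close to the identity. For a cut, the $C^1$ distance from $\Gamma_j$ to the identity in the flat metric is $O(Q_j^2e^{-\sqrt{Q_j}})$, with an absolute constant.

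Thus, if $Q_0$ is large and $h$ is small, $\Gamma=\Gamma_{J-1}\circ\dots\circ\Gamma_0$ is within $1/100$ of the identity in this $C^1$ distance on $\cR\cap\{\rho\le I\le3/4\}$. By (\ref{affine}) and (\ref{jet}), on that set
\[
\tilde f=\Gamma^\sharp(f_J+R),\qquad |R_\theta|,|R_I|\le C_1h^2,
\]
where $C_1$ depends only on $\alpha$, $\rho$ and the earlier stages. We start the stage late enough that $Q_J\ge C_1$ and that $h$ is as small as was just required.

Lemma \ref{drift} now gives an orbit of $X_{f_J+R}$ from $I=3\rho$ to $I=1/2$. Its preimage under $\Gamma$ is an orbit of $X_{\tilde f}$ on the level $H=h$ which joins $\{I\le4\rho\}$ to $\{I\ge1/4\}$. Along the stages $\rho$ and $h$ tend to $0$, and $I'=\alpha I-h$. So there are orbits which pass arbitrarily close to the origin and leave a fixed neighbourhood of it.
\end{proof}

\emph{Problem.} Is every non--Brjuno number the rotation number of an unstable elliptic fixed point of an analytic area preserving map? Our orbits escape on a sequence of nonzero energy levels, so the construction does not answer this question.

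\appendix

\section{Continued fractions}\label{appA}

The denominators of the convergents satisfy $q_n\ge2^{(n-1)/2}$, so $\sum q_n^{-c}<\infty$ for every $c>0$. In particular the indices with $\log q_{n+1}<q_n^{9/10}$ make a finite contribution to $B(\alpha)$. If $B(\alpha)=+\infty$, the sum over the other indices diverges. It still diverges when its terms are multiplied by a positive constant and truncated at $1/100$.

The Brjuno condition is invariant under $\alpha\mapsto-\alpha$ and $\alpha\mapsto1/\alpha$. It is equivalent \cite{Brjuno} to
\begin{equation}\label{dyadic}
\sum_{m=1,2,4,\dots}\frac1m\log\frac1{\gamma_m(\alpha)}<+\infty,\qquad
\gamma_m(\alpha)=\min_{1\le j\le2m+1}\dist(j\alpha,\Z).
\end{equation}

\section{A gluing lemma}\label{appB}

Let $0<\delta<1/100$. Let $\Omega\subset\X$ be a pseudoconvex open set, invariant under conjugation, on which
\[
|I|<10,\qquad|\im\theta|,|\im\tau|\le\delta^{-1}+3\log^+(1/|I|).
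\]
Let $\varphi:\Omega\to[0,1]$ be invariant under conjugation and locally $\delta^{-1}$--Lipschitz, and assume that $|I|>\delta$ where $0<\varphi<1$. For $0\le r\le1$ put
\begin{gather*}
\Omega_r=\{x\in\Omega:\dist(x,\partial\Omega)>r\delta\},\\
D^0_r=\Omega_r\cap\{\varphi<1-r/3\},\qquad D^1_r=\Omega_r\cap\{\varphi>r/3\},\qquad O_r=D^0_r\cap D^1_r .
\end{gather*}
The set $\Omega_r$ is pseudoconvex, being the interior of an intersection of translates of $\Omega$. If $r<r'$, then $D^i_r$ contains the $(r'-r)\delta/3$--neighbourhood of $D^i_{r'}$. The constants $C$ and $N$ below are absolute.

\begin{lemma}\label{cousin}
Let $0\le r<r'\le1$. Every holomorphic function $S$ of finite norm on $O_r$ can be written as $S^1-S^0$, with $S^i$ holomorphic on $D^i_r$ and
\[
\|S^i\|_{D^i_{r'}}\le\big((r'-r)\delta\big)^{-C}\|S\|_{O_r}.
\]
The splitting is linear, and it preserves reality and holomorphic dependence on $h$.
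\end{lemma}

\begin{proof}
Let $\chi=[5\varphi-2]$. The form $\beta=S\,\bar\partial\chi$, extended by zero, is $\bar\partial$--closed on $\Omega_r$. The weight
\[
\varpi=5\log|I|+|I|^2+\sqrt{1+(\delta\im\theta)^2}+\sqrt{1+(\delta\im\tau)^2}
\]
is smooth and strictly plurisubharmonic, and $e^\varpi\le C|I|^4$ on $\Omega$. On $O_r$ the function $e^{-\varpi}$ and the inverse of the Levi form of $\varpi$ are bounded by $\delta^{-C}$. So is the volume of $O_r$. The canonical bundle of $\X$ is trivialized by a holomorphic form of constant length. Therefore H\"ormander's estimate, in the form of \cite[Th\'eor\`eme 4.1]{Demailly}, gives a solution of $\bar\partial g=\beta$ on $\Omega_r$ with
\[
\int|g|^2e^{-\varpi}\le C\int|\beta|^2_{i\partial\bar\partial\varpi}\,e^{-\varpi}\le\delta^{-C}\|S\|^2 .
\]
We take the solution of least norm, which is linear in $S$ and respects conjugation. The functions $S^0=g-\chi S$ and $S^1=g+(1-\chi)S$ are holomorphic and obey an integral bound of the same form. The mean value inequality and $e^\varpi\le C|I|^4$ give the result.
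\end{proof}

\begin{lemma}\label{glue}
There is $N$ with the following property. For $i=0,1$ let $G_i$ be real and holomorphic on $D^i_0$, with $\|G_i\|\le1$. Let $\Gamma$ be a real canonical map on $O_{1/4}$, of size at most $\eta\le\delta^{2N}$, with $\Gamma^\sharp G_1=G_0$. Then there are a real holomorphic function $f$ on $\Omega_1$ and real canonical maps $\Gamma_i$ on $D^i_1$, of size at most $\delta^{-N}\eta$, such that
\[
f=\Gamma_i^\sharp G_i\quad\text{and}\quad\|f-G_i\|\le\delta^{-N}\eta\qquad\text{on }D^i_1 .
\]
\end{lemma}

\begin{proof}
We use the iteration of \cite{Forstneric}, with generating functions. Let $r_n=1/2-2^{-n-2}$ and $\Gamma^{(0)}=\Gamma$. Suppose that $\Gamma^{(n)}$ is canonical on $O_{r_n}$, with data $(\mathsf a,\mathsf b,W)$ of size at most $\eta_n$. Put $S_n=I\mathsf a-W$. Modulo $d\tau$ we have $dW=\mathsf b\,d\theta+(I+\mathsf b)\,d\mathsf a$, hence
\[
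dS_n=\mathsf a\,dI-\mathsf b\,d\theta-\mathsf b\,d\mathsf a .
\]
So $(\mathsf a,\mathsf b,W)$ equals $\mathcal L(S_n)$ up to quadratic terms, where $\mathcal L(S)=(S_I,-S_\theta,IS_I-S)$. Likewise, up to quadratic terms, the data of $\exp S$ are $\mathcal L(S)$, and data add under composition.

Split $S_n=S_n^1-S_n^0$ by Lemma \ref{cousin}, with $r=r_n$ and $r'=(r_n+r_{n+1})/2$, and put
\[
\Gamma^{(n+1)}=\exp(-S^1_n)\circ\Gamma^{(n)}\circ\exp S^0_n .
\]
The linear terms cancel. By Cauchy's estimates, $\Gamma^{(n+1)}$ is defined on $O_{r_{n+1}}$ and has size at most $\eta_{n+1}=(2^n/\delta)^C\eta_n^2$, provided that $(2^n/\delta)^C\eta_n\le1$. For $N$ large this holds for all $n$, and $\eta_n$ tends to $0$ superexponentially. The compositions $\exp S^i_0\circ\dots\circ\exp S^i_n$ converge on $D^i_{1/2}$ to real canonical maps $\Gamma_i$ of size at most $\delta^{-C}\eta$, and $\Gamma\circ\Gamma_0=\Gamma_1$ on $O_{1/2}$. By (\ref{affine}), $\Gamma_1^\sharp G_1=\Gamma_0^\sharp G_0$ there, and this defines $f$. The last bound follows from Cauchy's estimates and the general formula
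\[
\Gamma^\sharp G=G\circ\Gamma+\alpha\mathsf b+W_\tau-(I+\mathsf b)\mathsf a_\tau .\qedhere
\]
\end{proof}

\section{Sharpness of the arithmetical hypothesis}\label{appC}

This appendix is not used in the proof of Theorem \ref{main}, and its notation is independent. It adapts R\"ussmann's stability theorem \cite{Russmann} from maps to flows, where all energy levels near $0$ must be controlled at once.

\begin{proposition}\label{stable}
If $\alpha\in(0,1)$ is a Brjuno number, the origin is stable for every real analytic Hamiltonian $H=\alpha I_1-I_2+O(3)$.
\end{proposition}

We need R\"ussmann's linearization theorem with uniform constants, so we recall its proof. Let $B_r\subset\C^2$ be the bidisc of radius $r$.

\begin{lemma}\label{russ}
Let $\beta$ be a Brjuno number and $c>0$. Let $L=\operatorname{diag}(\lambda,\lambda^{-1})$, with $1/2\le|\lambda|\le2$ and $|\lambda^j-1|\ge c\dist(j\beta,\Z)$ for all $j\in\Z$. Let $F=L+f$ be formally linearizable, with $f=O(2)$ and $|f|\le r$ on $B_r$. Then $F$ has a linearization $B_{r_\infty}\to B_r$ tangent to the identity, where $r_\infty>0$ depends only on $\beta$, $c$ and $r$.
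\end{lemma}

\begin{proof}
Suppose that $f=O(m+1)$. By formal linearizability, $f$ has no resonant monomial of degree at most $2m$. So $\phi\circ L-L\phi=f+O(2m+1)$ has a solution with monomials of degrees $m+1,\dots,2m$. The coefficients of $\phi$ and of $\phi\circ L$ are at most $C/\gamma_m(\beta)$ times those of $f$. Define $r'$ by $(r'/r)^m=\gamma_m(\beta)/(C'm^4)$, with $C'$ large. Then $f/r'$ on $B_{r'}$, and $\phi/r'$ and $D\phi$ on $B_{r'}\cup LB_{r'}$, are bounded by $1/(100m)$. Hence $(\mathrm{id}+\phi)^{-1}\circ F\circ(\mathrm{id}+\phi)$ satisfies the same assumptions, with $2m$ and $(1-1/(2m))r'$ in place of $m$ and $r$. By (\ref{dyadic}) the radii have a positive limit. The composed conjugacies take values in $B_r$ and their Taylor coefficients stabilize, so they converge.
\end{proof}

Suppose also that $F$ preserves $dz\wedge d\zeta$. In linearizing coordinates this form is $L$--invariant, so its density is a function of the product of the coordinates. Therefore the linearization can be corrected to preserve area, and the circle action $(e^{it}z,e^{-it}\zeta)$ of these coordinates is Hamiltonian. Its Hamiltonian, normalized as $J=z\zeta+O(3)$, is a first integral of $F$ which is determined by $F$ already as a formal series. Lemma \ref{russ} bounds $J$ uniformly on a fixed bidisc.

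\begin{proof}[Proof of Proposition \ref{stable}]
\emph{Step 1: two return maps.} Put $z_j=(x_j+iy_j)/\sqrt2$ and $\zeta_j=(x_j-iy_j)/\sqrt2$. Orient time so that the linear flow is $(e^{i\alpha t}z_1,e^{-it}z_2)$. By Lyapunov's center theorem \cite[\S16]{SM}, after a real analytic symplectic change of variables the plane $z_1=\zeta_1=0$ is invariant, and on it $H$ is a function of $z_2\zeta_2$. In a cone $|z_1|,|\zeta_1|,|\zeta_2|\le C|z_2|$ we solve $H=h$ for $\zeta_2$ and use $z_2$ as time. Then $X=(z_1,\zeta_1)$ obeys an area preserving equation
\begin{equation}\label{reduced}
\frac{dX}{d\log z_2}=\operatorname{diag}(-\alpha,\alpha)X+O(|z_2||X|).
\end{equation}
Fix a small $r>0$. Integration along $z_2=re^{-it}$, $0\le t\le2\pi$, gives a holomorphic family $P_h$ of area preserving maps which fix $0\in\C^2$.

Let $Q_h$ be the real return map to $\{H=h,\ z_2=\zeta_2>0\}$. We consider it on an annulus $\cA=\{I_0\le|z_1|^2\le2I_0\}$, with $|h|\ll I_0\ll r^2$. It is exact symplectic. It suffices to show that for arbitrarily small $I_0$ no orbit of $Q_h$ crosses $\cA$ when $|h|$ is small enough.

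Integrating (\ref{reduced}) along the positive axis up to $z_2=r$ gives area preserving maps $T_h$ with $P_h\circ T_h=T_h\circ Q_h$. By Gronwall's lemma,
\begin{equation}\label{transport}
T_0(X)=(r/z_2)^\alpha\big((0,\zeta_1)+O(r|X|)\big),\qquad z_2\sim\sqrt{\alpha z_1\zeta_1},
\end{equation}
for $I_0$ small. This holds on a complex neighbourhood of $\cA$ of fixed size in logarithmic coordinates. As $\alpha<1$, the solutions stay in the cone and $T_0(\cA)$ shrinks to $0$ with $I_0$.

\smallskip
\emph{Step 2: the level $h=0$.} By Arnold's theorem we may assume that for each $n$, in suitable coordinates, $H=(\alpha I_1-I_2)U(I_1,I_2)+O(n)$ with $U(0)=1$. In these coordinates, divided by a small number $\varrho$, the holonomy along the unit circle of the $z_2$--plane is linear up to $O(\varrho^{n-2})$. It is conjugate to $P_0$, and its $m$--th Birkhoff coefficient is $\varrho^{2m}$ times that of $P_0$. Letting $\varrho\to0$, we see that $P_0$ is formally linearizable, with multipliers $e^{\pm2\pi i\alpha}$.

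By Lemma \ref{russ}, $P_0$ has area preserving linearizing coordinates $(z',\zeta')$, with linear part $\mathrm{id}+O(r)$. By (\ref{transport}) and Cauchy's estimates, $\zeta'\circ T_0$ embeds $\cA$ in $\C^*$, its image contains a round annulus, and it conjugates $Q_0$ to a rotation. So on an invariant subannulus there are real analytic action--angle variables in which $Q_0(\theta,I)=(\theta+2\pi\alpha,I)$.

\smallskip
\emph{Step 3: twist of finite order in $h$.} The small divisors decrease subexponentially. Hence for each $n$, averaging brings $Q_h$ to the form
\[
(\theta+2\pi A_n(I,h),\,I)+O(h^n),
\]
with $A_n$ a real polynomial in $h$ of degree less than $n$. Suppose that some $A_n$ depends on $I$. Then on a subannulus $Q_h$ has a twist of exact order $h^k$, for some $k<n$. Moser's small twist theorem \cite[\S\S32--34]{SM} gives invariant circles for all small $h$, and $\cA$ cannot be crossed.

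We may thus assume that for some $\cA$ no $A_n$ depends on $I$. In the same way, near $0$ and modulo $h^n$, we bring $P_h$ to the form $(e^{2\pi ia_n}z',e^{-2\pi ia_n}\zeta')$, with $a_n=a_n(z'\zeta',h)$. Through $T_h$, regard $z'\zeta'$ and $\vartheta=i\log\zeta'$ as functions of $(\theta,I,h)$; the difference $\vartheta-\theta$ is periodic. Modulo $h^n$ the function $z'\zeta'$ is invariant under $\theta\mapsto\theta+2\pi A_n(h)$, so it does not depend on $\theta$. Averaging the increment of $\vartheta$ then gives $a_n=A_n(h)$ modulo $h^n$.

Write $e^{\pm2\pi ia(h)}$ for the multipliers of $P_h$, with $a(0)=\alpha$. We have shown that $a$ is real for real $h$. We have also shown that the Birkhoff coefficients of $P_h$, which are meromorphic in $h$ on a fixed disc, vanish identically. So $P_h$ is formally linearizable whenever $a(h)\notin\mathbb Q$. In coordinates $(z,\zeta)$ which diagonalize $DP_h(0)$, let $J_h$ be the formal integral introduced after Lemma \ref{russ}. Its coefficients are meromorphic in $h$, with poles only where $a(h)\in\mathbb Q$.

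\smallskip
\emph{Step 4: there are no small real poles.} Suppose that $h_0$ is one, with $a(h_0)=p/q$. Then $a$ is not constant, so $a'(h_0)\ne0$. On jets of a fixed order, composition with $P_h^q$ has spectrum near $1$, so its logarithm is holomorphic near $h_0$. For $a(h)\notin\mathbb Q$ this logarithm is $2\pi(qa(h)-p)$ times the generator of the circle action. Hence the pole of $J_h$ is simple.

Let $R$ be the homogeneous part of lowest degree $d\ge3$ of the residue. With $h=h_0+\epsilon^{d-2}$, the series $\epsilon^{-2}J_h(\epsilon z,\epsilon\zeta)$ tends coefficientwise to $z\zeta+R$ as $\epsilon\to0$. Thus $z\zeta+R$ has Birkhoff normal form $z\zeta$, which means that the action of its level $E$ is $E$. Write $z=\sqrt Ie^{i\theta}$, $\zeta=\sqrt Ie^{-i\theta}$ and $R=I^{d/2}\hat R(\theta)$. By Lagrange's inversion formula this action is
\[
E+\sum_{n\ge1}\frac{(-1)^n}{n!}\Big(\frac{\partial}{\partial E}\Big)^{n-1}\!\big(E^{nd/2}\big)\int_0^{2\pi}\hat R^n\,\frac{d\theta}{2\pi}.
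\]
So all positive powers of the trigonometric polynomial $\hat R$ have mean zero. By the theorem of Duistermaat and van der Kallen \cite{DK}, this forces the frequencies of $\hat R$ to be all positive or all negative.

On the other hand, for small real $h\ne0$ the real structure preserves the complex annulus $\{z_1=\zeta_1=0,\ H=h\}$ and the homotopy class of the loop which defines $P_h$. Composing it with a holonomy map gives an antiholomorphic germ $\iota_h$ which commutes with $P_h$ and is continuous in $h$ near $h_0$. For $a(h)\notin\mathbb Q$ it commutes with the formal circle action, so $J_h\circ\iota_h=\overline{J_h}$. In the limit, $D\iota_{h_0}(0)$ commutes with the linear circle action and $R\circ D\iota_{h_0}(0)=\bar R$. The set of frequencies of $\hat R$ is therefore symmetric, a contradiction.

\smallskip
\emph{Step 5: convergence.} We claim that $J_h$ is uniformly bounded on a fixed bidisc for small real $h$. If $a$ is constant, this is Lemma \ref{russ}. Otherwise choose a small real $h_1$, of either sign, such that $a(h_1)$ is Diophantine. Consider the closed square in the $a$--plane whose diagonal joins $\alpha$ to $a(h_1)$, and the branch of $a^{-1}$ which maps this diagonal to the segment from $0$ to $h_1$. On the boundary of the square, $\dist(ja,\Z)\ge\dist(j\beta,\Z)/\sqrt2$, where $\beta$ is the nearer end of the diagonal. So Lemma \ref{russ} gives uniform geometric bounds on the coefficients of $J_h$ there. By Step 4 and the maximum principle, the same bounds hold on the diagonal. This proves the claim.

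For every small enough $\cA$, then, $J_h\circ T_h$ is a first integral of $Q_h$, and it converges uniformly as $h\to0$ to a nonconstant function of the action $I$. Choose two invariant circles of $Q_0$ on which the limit takes different values. An orbit of $Q_h$ which crosses $\cA$ passes within $o(1)$ of both. This is impossible for small $h$.
\end{proof}

\end{document}
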